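\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title{Stable polynomial skew products of $\CC^k$ that are not Axiom A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
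If an endomorphism of $\PP^k$ is expanding on its Julia set $J$, the support of the measure of maximal entropy, then $J$ moves holomorphically under perturbation. In dimension one, the converse is Fatou's hyperbolicity conjecture. We show that the converse is false in high dimension. For every $k\geq 11$ and every large degree, we construct an open set of endomorphisms, surrounding a polynomial skew product, over which $J$ moves holomorphically and in which no map is expanding on $J$ or Axiom A. The construction rests on an inverse branch that simulates a rescaled copy of itself and, in doing so, damps every small perturbation.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial skew product of $\CC^k$ is a polynomial map $(z,w)\mapsto(p(z),Q(z,w))$, where $z\in\CC$ and $w\in\CC^{k-1}$. We consider those which belong to the space $\cH_d(\PP^k)$ of holomorphic endomorphisms of $\PP^k$ of degree $d\geq2$. The Julia set $J_f$ of $f\in\cH_d(\PP^k)$ is the support of its measure of maximal entropy, and $f$ is {\bf hyperbolic} if it is uniformly expanding on $J_f$. Axiom A maps are hyperbolic.

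Jonsson proved that the Julia set of a hyperbolic map moves holomorphically \cite{J2}, and he characterized the Axiom A skew products of $\CC^2$ by their postcritical sets \cite{J1}. DeMarco and Hruska determined where these postcritical sets accumulate, and used the motion to tell hyperbolic components apart \cite{DH}. In this paper we address the question behind any such classification: do the hyperbolic components account for all stable behavior?

\head{Stability and hyperbolicity.}
For $k=1$, stable maps are dense \cite{MSS,Ly}, so the assertion that stability implies hyperbolicity is Fatou's conjecture. Berger \cite{Ber} surveys the parallel conjectures for other classes of maps. For $k\geq2$, the theory of stability is due to Berteloot, Bianchi and Dupont \cite{BBD}; see \cite{BJX} for its present state. Astorg and Bianchi showed that, among skew products of $\CC^2$, a stable component which contains one hyperbolic map consists of hyperbolic maps, and they related the existence of other stable components to non-autonomous iteration \cite{AB}.

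Open sets of non-hyperbolic maps were found by Dujardin \cite{Du} and Taflin \cite{Ta}, but they lie in the bifurcation locus. Stable families of non-hyperbolic maps are easily obtained by imposing a persistent critical relation, but they have positive codimension. To our knowledge, no open set of stable non-hyperbolic maps has appeared in the literature, for any $k$.

\head{Main result.}
Let $C_f$ be the critical set of $f$, and let $PC_f$ be the closure of $\bigcup_{n\geq1}f^n(C_f)$.

\begin{thm}\label{thm:main}
Let $k\geq11$. For all sufficiently large $d$, there is an open ball $U\subset\cH_d(\PP^k)$, centered at a polynomial skew product $F$ with hyperbolic base, such that:
\begin{enumerate}
\item the Julia set moves holomorphically over $U$: there are homeomorphisms $h_f:J_F\to J_f$, depending holomorphically on $f\in U$, with $h_F=\id$ and $h_f\circ F=f\circ h_f$;
\item for every $f\in U$, the set $J_f$ contains no critical point, and all cycles in $J_f$ are repelling;
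\item for every $f\in U$, the set $J_f$ contains a nonempty compact set $A_f$ without periodic points, which is mapped homeomorphically onto itself and meets $PC_f$;
\item no $f\in U$ is hyperbolic or Axiom A.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
For these $k$ and $d$, hyperbolic maps are not dense in the stability locus of $\cH_d(\PP^k)$.
\end{cor}

Thus the higher-dimensional form of Fatou's conjecture is false, both for stability in the sense of \cite{BBD} and for the stronger notion in (1). The dimensions $2\leq k\leq10$ are not covered by our construction.

\head{A map that repairs itself.}
Since $J_f$ is backward invariant, it suffices to find an inverse branch $g$ of $f$ with an open set of bounded orbits which are not asymptotically periodic, and to send a piece of $J_f$ into that open set. The difficulty is that these orbits must survive every perturbation of $f$, with the same itinerary.

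Our $g$ is close to a piecewise map of $\CC^4$ whose pieces are affine or M\"obius in each coordinate. Such a map can run a program, and ours runs a program that simulates the map itself at a smaller scale. It is therefore a fixed point of a renormalization operator. Each simulated step is performed forwards and backwards many times, in many systems of coordinates, so that the first-order effects of a perturbation nearly cancel. The fixed point is then attracting, and all nearby maps are infinitely renormalizable with the same combinatorics.

\head{Sources of the method.}
Self-simulation as a protection against errors is due to G\'acs \cite{Ga}, and our use of the recursion theorem follows the fixed-point tile sets of \cite{DRS}. The encoding of Turing machines by piecewise affine maps is Moore's \cite{Mo}, and reversible computation is Bennett's \cite{Ben}. Cancelling a systematic error by averaging over changes of coordinates is the principle of dynamical decoupling in quantum control \cite{VK,KV}. In the last step we perturb a H\'enon-like map to an endomorphism, as in \cite{FW}, and we place different fiber maps over different parts of a Cantor base, as in \cite[\S7]{DH}. The open set of orbits of $g$ is a kind of wandering domain; those of \cite{ABDPR,BB} arise from different mechanisms, at specially chosen parameters.

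\head{Organization of sections.}
Section \ref{sec:background} lists the results we quote. In Section \ref{sec:words}, we show that compositions of finitely many fixed maps of $\CC^2$ can be made insensitive to perturbation of those maps. In Section \ref{sec:machine}, we build the self-simulating map, and in Section \ref{sec:renorm} we prove that it is an attracting fixed point of renormalization. In Section \ref{sec:endo}, we realize it as an inverse branch of an endomorphism and prove Theorem \ref{thm:main}. The last section lists some open problems.

\section{Background}\label{sec:background}

We write $D(a,r)$ for an open disk, $\DD$ for the unit disk, and $\|\cdot\|$ for the maximum norm. The pull-back of a vector field is $\Phi^*X=(D\Phi)^{-1}X\circ\Phi$.

\head{Endomorphisms.}
The set $J_f$ is completely invariant, $f$ is transitive on it, and it contains repelling cycles. If a point lies in no $f^n(C_f)$, then the closure of its backward orbit contains $J_f$. See \cite{DS} for these facts. If $f$ is Axiom A, then $J_f$ lies in a basic set containing a repelling cycle, so $f$ is hyperbolic.

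\begin{thm}\cite[Theorem 2.1]{Ue}\label{thm:ueda}
The inverse branches of the iterates of $f$ on a ball disjoint from $PC_f$ form a normal family.
\end{thm}

\head{Stability.}
In the next statement, $\cJ$ is the support of an equilibrium web.

\begin{thm}\cite[Theorem 1.1, Proposition 2.2, Lemma 2.5]{BBD}\label{thm:bbd}
Let $U$ be a ball in $\cH_d(\PP^k)$. Suppose that some point of $\PP^k$ lies in no $f^n(C_f)$ with $f\in U$ and $n\geq1$. Then $U$ lies in the stability locus. Moreover, there is a compact family $\cJ$ of holomorphic maps $\zeta:U\to\PP^k$, invariant under $\zeta\mapsto(f\mapsto f(\zeta(f)))$, such that $J_f=\{\zeta(f):\zeta\in\cJ\}$ for all $f\in U$.
\end{thm}

\begin{lem}\cite[\S3]{BJX}\label{lem:unique}
If $\sup_n\|Df_0^n(a)X\|=\infty$ for every tangent vector $X\neq0$ at $a$, then at most one $\zeta\in\cJ$ satisfies $\zeta(f_0)=a$.
\end{lem}

Indeed, restrict two such maps to a disk through $f_0$. The first nonzero Taylor coefficient of their difference is multiplied by $Df_0^n(a)$ under iteration, but it stays bounded by Cauchy's estimates.

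We also use the following fact. If $K$ is a compact subset of a bounded open set $O\subset\CC^k$, then holomorphic maps into $O$ with values in $K$ contract the infinitesimal Kobayashi metrics by a uniform factor $\theta<1$. This holds because a holomorphic disk in $K$ can be dilated about its center by a fixed factor without leaving $O$.

\head{Programs.}
Fix a standard numbering of Turing machines, which we call programs.

\begin{thm}[Kleene; see {\cite[\S11.2]{Ro}}]\label{thm:kleene}
For every total computable map $i\mapsto i'$, there is an $i$ such that programs $i$ and $i'$ compute the same partial function.
\end{thm}

\section{Compositions that are insensitive to perturbation}\label{sec:words}

In this section we work in $\CC^2$ and prove Proposition \ref{prop:correct}. It allows us to lengthen a composition, without changing its value, so that a perturbation of the factors acts on it, to first order, almost as a change of coordinates.

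\head{Gates.}
Let $\cA=\ZZ[i,1/30]$, a dense subring of $\CC$. Let $\Gamma$ be the group of maps $x\mapsto Mx+t$ with $M\in GL_2(\cA)$ and $t\in\cA^2$. The ring $\cA$ is Euclidean, and it is spanned additively by its finitely generated group of units. Hence $GL_2(\cA)$ is finitely generated. Fix a finite subset of $\Gamma$, closed under inversion, which contains generators of $GL_2(\cA)$ and the maps
\begin{gather*}
\id,\qquad x/2,\qquad \omega x,\qquad (x_1,x_2/2),\qquad (x_1+x_2,x_2),\\
\tau_j(x)=x+e_j,\qquad \pi_\beta(x)=x/16+\beta e_1,
\end{gather*}
where $\omega=(3+4i)/5$, $j\in\{1,2\}$ and $\beta\in\{0,1\}$. These are the {\bf affine gates}. The linear ones and $\tau_1$ generate $\Gamma$.

Let $\Delta=D(0,\rho)^2$, where $\rho\geq4$ is a large power of $2$, specified in the proof of Lemma \ref{lem:rigid} in terms of the affine gates alone. There are four more gates. Two are
$$P(x)=\Big(\frac{x_1}{1-x_1/(2\rho)},\,x_2\Big)$$
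and $P^{-1}$. The other two are the {\bf tests} $T_0,T_1$, where $T_\beta$ is the identity map of $\Delta_\beta=D(\beta,1/4)\times D(0,\rho)$. The domain $\Delta_\gamma$ of a gate $\gamma$ is $\Delta_\beta$ for $T_\beta$, and $\Delta$ otherwise. Fix a bidisk $\Delta^+$ about $0$, with radius a power of $2$, which contains the closures of all the sets $\gamma(\Delta_\gamma)$.

\head{Frames and words.}
A {\bf frame} on a compact set $\Omega\subset\CC^2$ is an injective holomorphic map $\Phi$ defined near $\Omega$. Given a word $w=\gamma_1\cdots\gamma_n$ in the gates, put $\Phi_0=\Phi$ and $\Phi_t=\gamma_t\circ\Phi_{t-1}$. We say that $w$ is {\bf admissible} at $\Phi$, and {\bf leads} from $\Phi$ to $\Phi_n$, if $\Phi_{t-1}(\Omega)\subset\Delta_{\gamma_t}$ and $\Phi_t(\Omega)\subset\Delta$ for $1\le t\le n$. The inverse word $w^{-1}$ then leads back. Admissibility depends only on the set $\Phi(\Omega)$.

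Throughout, $\lambda$ denotes a small power of $1/2$. A frame $\Phi$ is {\bf accessible} if, for all small $\lambda$, some word leads from $\lambda\cdot\id$ to $\lambda\Phi$. Put $\phi_0(x)=x/(1-x)$.

\begin{lem}\label{lem:access}
Compositions and inverses of accessible frames are accessible, and any two accessible frames on $\Omega$ with values in $\Delta$ are joined by a word. Elements of $\Gamma$ are accessible on every compact set, and $(\phi_0(x_1),x_2)$ is accessible on compact subsets of $\{|x_1|<1\}$.
\end{lem}

\begin{proof}
For the first sentence, concatenate and invert words, and note that repeated halving leads from $\Phi$ to $\lambda\Phi$. Linear gates commute with $\lambda$. The shear $(x_1+\lambda x_2,x_2)$ is obtained by contracting $x_2$, applying $(x_1+x_2,x_2)$, and expanding $x_2$ again. Its commutator with $\tau_2$ is the translation by $\lambda e_1$, and this word is admissible on a neighborhood of $0$ independent of $\lambda$. So $\tau_1$ is accessible. Finally, $P^{2\rho/\lambda}$ leads from $\lambda\cdot\id$ to $\lambda(\phi_0(x_1),x_2)$ through frames $\lambda(x_1/(1-tx_1),x_2)$ with $0\leq t\leq1$.
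\end{proof}

In particular, all gates are accessible. So is the map which applies $a+b\phi_0(cx)$ to one coordinate, where $a\in\cA$, $b,c\in\cA^\times$ and $|cx|<1$. All M\"obius maps below have this form or are affine over $\cA$.

\begin{lem}\label{lem:separate}
Let $K_0,K_1\subset\Delta$ be compact. Suppose that their projections to one of the axes are covered by finitely many disjoint closed disks, none of which meets both projections. Then some word is admissible on $K_0\cup K_1$ and sends $K_\beta$ into $\Delta_\beta$.
\end{lem}

\begin{proof}
Say the axis is the first. On $\overline{D(0,\rho)}$, the closed span of $1$ and the functions $\phi_0(\lambda x)$ contains all polynomials, since a functional which annihilates them annihilates every Taylor coefficient in $\lambda$. By Runge's theorem, some $\cA$-linear combination $\phi$ of these functions is within $1/8$ of $\beta$ on the projection of $K_\beta$. The map $(x_1,x_2+c\phi_0(\lambda x_1))$ is conjugate to a linear shear by an accessible map. Hence $(\lambda x_2+\phi(x_1),x_1)$ is accessible, and it has the required property for small $\lambda$.
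\end{proof}

\head{Errors.}
Let $V$ be the Hilbert space of families $v=(v_\gamma)$, where $v_\gamma$ is a square-integrable holomorphic vector field on $\Delta_\gamma$. The {\bf error} of a word admissible at $\Phi$ is the operator
$$E(w,\Phi)v=\sum_{t=1}^n\Phi_{t-1}^*v_{\gamma_t}.$$
It is bounded from $V$ to the bounded holomorphic fields on a neighborhood of $\Omega$. If each $\gamma$ is replaced by $\gamma+D\gamma\cdot v_\gamma$, then $\Phi_n$ is replaced by $\Phi_n\circ(\id+E(w,\Phi)v)$, to first order. Errors add under concatenation, and $E(w,\Phi\circ\kappa)=\kappa^*E(w,\Phi)$.

\begin{prop}\label{prop:correct}
There is a linear map $v\mapsto\xi_v$ from $V$ to the holomorphic fields on $\Delta$, bounded on each compact subset of $\Delta$, with the following property. Let $\Omega$ be the closure of $\Delta$, $\Delta_\beta$ or $\Delta^+$. Let $w_1,w_2$ be words admissible at accessible frames on $\Omega$, where $w_1$ starts at $\Phi$ and $w_2$ ends at $\Phi'$. For every $\eps>0$, some word of the form $w=w_1w'w_2$ leads from $\Phi$ to $\Phi'$ and satisfies
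\begin{equation}\label{eq:correct}
\sup_\Omega\big\|E(w,\Phi)v-(\Phi'^*\xi_v-\Phi^*\xi_v)\big\|\leq\eps\|v\|\qquad(v\in V).
\end{equation}
\end{prop}

After composing all frames with an element of $\Gamma$, we may take $\Omega=\overline\DD{}^2$. A {\bf loop} is a word leading from $\id$ to $\id$ on this set. Let $H$ be the space of bounded holomorphic fields on $\DD^2$, and let $\cE$ be the norm closure of the set of errors of loops, viewed as operators $V\to H$. Let $\cS$ be the set of accessible frames which map $\overline\DD{}^2$ into itself.

\begin{lem}\label{lem:group}
$\cE$ is an additive group, and $\kappa^*\cE\subset\cE$ for all $\kappa\in\cS$.
\end{lem}

\begin{proof}
Clearly $\cE$ is closed under addition. For $\kappa\in\cS$, fix a word $u_\kappa$ leading from $\id$ to $\kappa$. If $\ell$ is a loop, so is $\ell^\kappa=u_\kappa\ell u_\kappa^{-1}$, and
$$E(\ell^\kappa)=\kappa^*E(\ell)+E(u_\kappa u_\kappa^{-1}).$$
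It is therefore enough to show that every loop is the beginning of a loop with arbitrarily small error.

The number $\omega$ has modulus $1$ and is not a root of unity. For infinitely many $N$, it lies within $2\pi/N^2$ of a primitive $N$-th root of unity. For these $N$ and for $n\neq0$, comparison with that root gives $|\sum_{j<N}\omega^{jn}|\leq(2\pi+1)|n|$. Also $\omega^N\to1$, so each of these sums tends to $0$. Given a loop $\ell_1$, the loop $\ell_2=(\ell_1\omega)^N(\omega^{-1})^N$ has error
$$\sum_{0\le j<N}(\omega^j)^*E(\ell_1\omega\omega^{-1}).$$
The homogeneous parts of $E(\ell_1\omega\omega^{-1})$ decay geometrically, and the part of degree $n$ is multiplied by $\sum_j\omega^{j(n-1)}$. So for suitable $N$, the operator $E(\ell_2)$ is within $\eps$ of an operator with values in the linear fields.

Put $\phi_\pm(x)=(x\pm6)/(8(x\mp2))$. These maps send $\overline\DD$ into itself, and $\phi_+/\phi_+'+\phi_-/\phi_-'=-x$. Hence the six frames $\kappa=(\pm\phi(x_1),\phi(x_2))$, with $\phi\in\{\id,\phi_+,\phi_-\}$, satisfy $\sum\kappa^*X=0$ for every linear field $X$. Therefore $\ell_3=\ell_2\prod_{\kappa\neq\id}\ell_2^\kappa$ has error $E(\ell_0)+O(\eps)$, where $\ell_0=\prod_{\kappa\neq\id}u_\kappa u_\kappa^{-1}$ does not depend on $\ell_1$. Given $\ell$, take $\ell_1=\ell_0\ell$ and delete the initial $\ell_0$ from $\ell_3$. The result begins with $\ell$ and has error $O(\eps)$.
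\end{proof}

\begin{lem}\label{lem:irred}
A nonzero closed subspace $I\subset H$ which is invariant under all $\kappa^*$, $\kappa\in\cS$, contains every polynomial field.
\end{lem}

\begin{proof}
By invariance under $x/2$, the space $I$ contains the lowest homogeneous part of each of its elements, and hence all of the homogeneous parts. Let $X\in I$ be homogeneous, and let $g\in\Gamma$ or $g=P$. Then $g^*X$ is a multiple of $(\lambda g)^*X$, so it lies in $I$. Since $\Gamma$ is Zariski dense in the affine group, the polynomial fields in $I$ are invariant under that group. Taking the second term of $P^*X$, we see that they are invariant under the bracket with $x_1^2\partial_1$.

Differentiating, we find that $I$ contains the constant fields. Bracketing gives $x_1\partial_1$, hence all linear fields, and then $x_1^2\partial_1$ and all $x_1^n\partial_2$. The homogeneous fields of degree $n\ge1$ form a sum of two irreducible $GL_2(\CC)$-modules, one of which consists of the divergence-free fields. So $I$ contains all quadratic fields, including $x_1x_2\partial_2$. Bracketing again gives all $x_1^nx_2\partial_2$, which have nonzero divergence. The lemma follows.
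\end{proof}

Let $Z\subset V$ be the common kernel of the operators in $\cE$.

\begin{lem}\label{lem:all}
Let $T$ be a bounded operator from $V$ to the bounded holomorphic fields on a neighborhood of $\overline\DD{}^2$. If $T$ vanishes on $Z$, then $T\in\cE$.
\end{lem}

\begin{proof}
Put $X_0=x_1^2\partial_2$ and $W=\{\varphi\in V^*:\CC\,\varphi\otimes X_0\subset\cE\}$, a closed subspace of $V^*$. We claim that for each $S\in\cE$, the coefficient $\varphi$ of $X_0$ in $S$ belongs to $W$. For $\kappa=(x_1/2,x_2/3)$, the monomial fields are eigenvectors of $\kappa^*$. The eigenvalue of $X_0$ is $3/4$, and every other eigenvalue is $3$, $2$, $3/2$, $1$, or at most $2/3$. Let $\chi(t)=(t-3)(t-2)(2t-3)(t-1)$. Choosing integers $N_j$ suitably, we can make $N_j(\kappa^*)^j\chi(\kappa^*)S$ converge to any real multiple of $\varphi\otimes X_0$. Pulling back by $x\mapsto ix$ gives the imaginary multiples. This proves the claim.

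If $v$ is annihilated by $W$, then the closed span of $\{Sv:S\in\cE\}$ is invariant and does not contain $X_0$. By Lemma \ref{lem:irred} it is zero, so $v\in Z$. Hence $W$ contains every functional vanishing on $Z$. For $\varphi\in W$, Lemma \ref{lem:irred} applied to $\{X:\CC\,\varphi\otimes X\subset\cE\}$ shows that $\varphi\otimes X\in\cE$ for all polynomial $X$. So the Taylor truncations of $T$ lie in $\cE$, and they converge to $T$.
\end{proof}

\begin{lem}\label{lem:rigid}
For $v\in Z$, there is a holomorphic field $\xi$ on $\Delta$ such that $v_\gamma=\gamma^*\xi-\xi$ on $\Delta_\gamma\cap\gamma^{-1}\Delta$ for all gates $\gamma$. It depends linearly on $v$, and boundedly on compact subsets of $\Delta$.
\end{lem}

\begin{proof}
A word with trivial composition, admissible near $0$ or near $e_1$, can be conjugated to a loop, so its error vanishes on $v$. Thus $v_{T_\beta}=0$, and the error $c(g)$ of a word admissible near $0$ depends only on its composition $g$. We have $c(g\circ h)=h^*c(g)+c(h)$. These properties persist when we subtract a coboundary $\gamma^*\xi-\xi$ from $v$. We will use finitely many words in the affine gates, chosen independently of $\rho$, and we take $\rho$ so large that all of them are admissible near $0$. Identities for $c(\gamma)$ near $0$ extend to the connected set $\Delta\cap\gamma^{-1}\Delta$.

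Pull-back by $h(x)=x/2$ multiplies fields of degree $n$ by $2^{1-n}$. After subtracting a coboundary, we may therefore assume that $c(h)$ is linear. A linear gate $g$ commutes with $h$, so $(h^*-1)c(g)=(g^*-1)c(h)$, and $c(g)$ is linear too. The map $\tau_1$ commutes with $(x_1,x_2/2)$ and $(x_1+x_2,x_2)$, so the part of $c(\tau_1)$ of degree $n\geq2$ is invariant under both. The first invariance puts it in the form $ax_1^n\partial_1+bx_1^{n-1}x_2\partial_2$, and the second gives $a=b=0$. Writing the other affine gates as words in these, we find that $c(\gamma)$ is an affine field for every affine gate $\gamma$.

Assignments of affine fields to the affine gates form a finite-dimensional space. So finitely many relations suffice to ensure that $c$ extends to a cocycle on $\Gamma$. The linear part of $c$ is a homomorphism on the group generated by $h$ and the translations, in which each translation is a commutator. Hence $c(x\mapsto x+t)$ is a constant field $a(t)$, additive in $t$. For linear $g$, conjugating a translation by $g$ gives
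$$c(g)(t)+a(t)=g^{-1}a(gt).$$
For $g=i\cdot\id$ we have $4c(g)=c(g^4)=0$, so $a(it)=ia(t)$. Thus $a$ extends to a complex linear map. Subtracting the coboundary of this linear field makes $a=0$, and then $c=0$ on $\Gamma$.

Since $P$ commutes with $(x_1,x_2/2)$ and $\tau_2$, we have $c(P)=b(x_1)\partial_1$. The relation $P(2x)=2P^2(x)$ gives a linear equation for $b$. It is satisfied by $x_1^2$, and the order $n$ at $0$ of a nonzero solution obeys $2^{n-1}=2$. So $b=\alpha x_1^2$. Finally, $P^{2\rho}=(\phi_0(x_1),x_2)$, and
$$\phi_0(x-1)=\tfrac12\phi_0(x/2)-\tfrac12.$$
The errors of the two sides are $2\rho\alpha(x_1-1)^2\partial_1$ and $\rho\alpha x_1^2\partial_1$. Hence $\alpha=0$, and $c(P^{\pm1})=0$. Both coboundaries that we subtracted depend linearly and boundedly on $v$.
\end{proof}

\head{Proof of Proposition \ref{prop:correct}.}
Define $\xi_v$ by applying Lemma \ref{lem:rigid} to the orthogonal projection of $v$ to $Z$. By Lemma \ref{lem:access}, we can join the end of $w_1$ to $\id$, and $\id$ to the start of $w_2$. For the resulting word, the operator on the left of \eqref{eq:correct} vanishes on $Z$, because the sum telescopes. By Lemma \ref{lem:all}, its negative is a limit of errors of loops. Insert such a loop at the frame $\id$. \qed

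\section{A machine that simulates itself}\label{sec:machine}

In this section we construct the unperturbed system. Write points of $\CC^4$ as $u=(x,y)$, and call $x,y\in\CC^2$ the two {\bf blocks}. A {\bf machine} is a finite directed graph in which each edge is labelled by a gate and a block, subject to the following rule. At each vertex, either there is at most one outgoing edge, or there are exactly two, labelled $T_0$ and $T_1$ on the same block; and the same holds for the incoming edges.

An edge $e$ defines a map $\gamma_e$, which applies its gate to its block, on the domain $\Omega_e=\Delta_\gamma\times\Delta$ or $\Delta\times\Delta_\gamma$. Paths lead from one frame to another, and have errors, exactly as words do.

\begin{prop}\label{prop:machine}
There is a machine $\cM$ with distinguished vertices $o$ and $*$, and with a frame $\psi_q$ on the closure of $\Delta^+\times\Delta^+$ for each vertex $q$, such that:
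\begin{enumerate}
\item for each edge $e:q\to q'$, a path $w_e$ from $*$ to $*$, of length at least $2$, leads from $\psi_q$ to $\psi_{q'}\circ\gamma_e$ on $\overline\Omega_e$;
\item $o$ has no incoming edge and one outgoing edge, labelled $\id$, and a path $w_o$ from $o$ to $*$ leads from $\id$ to $\psi_o(u/4)$ on $\overline\DD{}^4$;
\item in any concatenation of paths $w_e$, the starting point of each factor and the edge $e$ it represents can be read from a bounded number of neighboring edges.
\end{enumerate}
\end{prop}

The construction depends on three parameters $s$, $\eps$ and $n_0$, which will be chosen in that order in Section \ref{sec:renorm}. The machine consists of two \emph{drivers}, which act on the simulated point, and two \emph{controllers}, which keep track of the simulated vertex.

\head{Balanced frames.}
A finite family of frames is {\bf balanced} if $\sum\Phi^*X=0$ for every affine field $X$.

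\begin{lem}\label{lem:balanced}
There are families $(\Phi_i)_{i\in\ZZ/2401}$ and $(\Psi_j)_{j\in\ZZ/2403}$ of accessible frames on $\overline{\Delta^+}$ with the following properties. Each frame acts by a M\"obius map in each coordinate. Within each family, the images are disjoint, and their projections to either axis are equal or disjoint. Each family is divided into two balanced classes, numbered $0$ and $1$, and class $0$ has one more element than class $1$.
\end{lem}

\begin{proof}
Consider the two sets of M\"obius maps
$$\{\pm x,\pm1/x\}\quad\mbox{and}\quad\Big\{\frac{cx}{x-2},\ \frac{c(x-1)}{x+1},\ \frac{c}{2x-1}\ :\ c=1,\tfrac12,-\tfrac13\Big\}.$$
Each satisfies $\sum1/\phi'=\sum\phi/\phi'=0$. For the second set, this is because $\sum1/c=0$ and the three values of $\phi/\phi'$ are $x-x^2/2$, $(x^2-1)/2$ and $1/2-x$. Within each set, the values at $x=3$ are distinct. Hence, for fixed $n\in10\ZZ$, the frames
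$$\big(\phi(3+\lambda x_1)+n,\ \tilde\phi(3+\lambda x_2)+n\big),$$
with $\phi,\tilde\phi$ ranging over one of the sets, form a balanced family of size $16$ or $81$. Each of $1200$, $1201$, $1202$ is a sum of copies of $16$ and $81$. Take unions of such families, with distinct $n$ and small $\lambda$.
\end{proof}

We multiply all these frames by a small power $s$ of $1/2$, keeping their names. Their images then lie in $\DD^2$. Put $m=2401\cdot2403$.

\head{The drivers.}
A {\bf message} consists of an \emph{order}, from the table below, and three bits $a,b,c\in\ZZ/2$. The {\bf $x$-driver} is a machine acting on the block $x$, with one entry vertex and one exit vertex for each message. For each entry message, each $i$, and each $\beta$ in the case of a test, it contains a path as in the table. The path ends at the exit with the same order and with the bits changed as shown. Here $\gamma$ is any gate other than a test.
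$$\begin{array}{l|c|c|c|l}
\mbox{order}&\mbox{on the closure of}&\mbox{from}&\mbox{to}&\mbox{change of bits}\\ \hline
\mbox{wait}&\Delta^+&\Phi_i&\Phi_i&\\
\mbox{class}&\Delta^+&\Phi_i&\Phi_i&a\mapsto a+\mathrm{class}(i)\\
\mbox{turn}&\Delta^+&\Phi_i&\Phi_{i+1}&\\
\mbox{test}&\Delta_\beta&\Phi_i&\Phi_i&c\mapsto c+\beta\\
(\gamma,+1)&\Delta&\Phi_i&\Phi_i\circ\gamma&\\
(\gamma,-1)&\Delta&\Phi_i\circ\gamma&\Phi_i&
\end{array}$$

To build it, attach to each entry a tree of tests which determines $i$, and also $\beta$ when the order is a test. At each branching, use Lemma \ref{lem:separate}, apply the test, and undo the word given by the lemma. Attach a tree of the same kind to each exit, and reverse it. Each required path now corresponds to its own leaf of an entry tree and its own leaf of an exit tree. Join these two leaves by an unbranched path given by Proposition \ref{prop:correct}. Then every path in the table satisfies \eqref{eq:correct}.

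The {\bf $y$-driver} is built in the same way from the frames $\Psi_j$, with the bit $b$ in place of $a$.

\head{The protocol.}
Let $\cM$ be any machine with a vertex $o$ that has no incoming edge. Form $\widetilde\cM$ by stretching each vertex $q$ into a path $q^{-2m}\to\cdots\to q^{2m}$ labelled by the identity. The following procedure moves a \emph{current vertex} of $\widetilde\cM$ across one edge. It is called a {\bf round}, and it consists of ten calls, made alternately to the $x$-driver and the $y$-driver. It begins with $a=b=c=0$.
\begin{itemize}
\item Calls 1, 2. Order ``class''. Put $\nu=(-1)^{a+b}$.
\item Calls 3, 4. Consider the edges leaving the current vertex if $\nu=1$, or entering it if $\nu=-1$. If they carry tests, order ``test'' on their block. If there is one edge, carrying another gate $\gamma\neq\id$, order $(\gamma,\nu)$ on its block. All other orders are ``wait''. Then move the current vertex across the edge, choosing $T_c$ in the case of tests.
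\item Calls 5, 6. If the edge just crossed is a test, order ``test'' on its block again, which resets $c$. All other orders are ``wait''.
\item Calls 7, 8. Order ``class'', which resets $a$ and $b$.
\item Calls 9, 10. Order ``turn''.
\end{itemize}
Number the rounds so that round $t$ uses the frames $\Phi_t$ and $\Psi_t$. Its direction $\nu(t)$ depends only on $t$ modulo $m$. Define $r(0)=0$ and $r(t+1)=r(t)+\nu(t)$ for $t\in\ZZ$. Since $2401$ and $2403$ are coprime, each pair $(i,j)$ occurs once in $m$ consecutive rounds. By the sizes of the classes,
\begin{equation}\label{eq:drift}
r(t+m)=r(t)+1,\qquad\mbox{and so}\qquad|r(t)-t/m|\leq m.
\end{equation}

A {\bf code} is a vertex of $\widetilde\cM$ together with the number of a call. Between two calls, the returned message and the code are replaced by the next message and code. This defines a finite partial map $\chi_\cM$, on the pairs whose order is the one prescribed above. It is injective: the only point to check is the move of the current vertex, and the edge crossed is determined by the new vertex, $\nu$ and $c$.

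We add one pair to the domain of $\chi_\cM$. Let $t_0<0$ be the last time with $r(t_0)=-2m-1$. A new message ``start'', with some fixed code, is sent to the message and code of call 5 in round $t_0$, with current vertex $o^{-2m}$, order ``wait'' and $c=0$. No other pair has this image, since $\nu(t_0)=1$ and no edge enters $o^{-2m}$.

\head{The controllers.}
For a binary word $\alpha=\beta_1\cdots\beta_n$, put $\pi_\alpha=\pi_{\beta_1}\circ\cdots\circ\pi_{\beta_n}$. For $x\in\overline\DD{}^2$, we regard $\pi_\alpha(x)$ as a stack of {\bf depth} $|\alpha|=n$ lying on $x$. It is within $1/8$ of $\beta_1e_1$. So the tests read the top symbol, $\pi_\beta$ pushes a symbol, and $\pi_\beta^{-1}$ pops it. Write $[\alpha]=0^{n_0}\alpha\,0^{n_0}$. A {\bf sweep} is an unbranched path which pops $0$ from $y$ and pushes $0$ on $x$, $n_0$ times over.

\begin{lem}\label{lem:controller}
From $n$, $n_0$ and two programs, one can effectively construct a machine using only pushes, pops, tests and the identity, with an entry and an exit for each message, as follows. For fixed programs and $n_0$, it has $O(n)$ vertices. Suppose the programs compute an injective partial self-map $\chi$ of $\{\mbox{messages}\}\times\{0,1\}^n$ and its inverse, and $\chi(\mu,\alpha)=(\mu',\alpha')$. Then a path from the entry $\mu$ to the exit $\mu'$ takes $(x,\pi_{[\alpha]}y)$ to $(\pi_{[\alpha']}x,y)$ for all $x,y\in\overline\DD{}^2$. It consists of a sweep depending only on $\mu$, a middle part, and a sweep depending only on $\mu'$. For each block,
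\begin{equation}\label{eq:depth}
\sum_{\mathrm{middle\ part}}16^{-\mathrm{depth}}\leq C\,16^{-n_0},
\end{equation}
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
This is Bennett's construction \cite{Ben}, with padding added to obtain \eqref{eq:depth}. Consider a finite list of rules, each replacing a state and two words on top of the stacks by a new state and two new words. Suppose that left sides with the same state are distinct and have the same lengths, and likewise for right sides. Such a list is realized by a machine: use a tree of tests and pops for the left sides, and a reversed tree for the right sides. Group the bits into cells of length $l$, and regard the two stacks as the two halves of a tape. We can then move along the tape, change adjacent cells and a finite memory injectively, and insert or delete known cells. We can also run a loop, provided the adjacent cells show whether it has just been entered and whether it is to be left.

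The middle part first pushes $l$ zeros on each stack, alternating between the stacks. It then converts $(\mu,\alpha)$ into cells, flanked by blank cells and two end markers. The cells have tracks for the tape of a Turing machine, for its head and state, for a history, and for a copy. Normalize the two programs so that each halts with its output in the cells of its input and blanks elsewhere.

A \emph{forward run} of a program repeats the following steps, starting at the left marker. Walk to the head and apply the rule of the program, remembering which rule it was. Walk to the right marker, and insert one blank cell inside it and one padding cell outside it. Walk to the left marker and do the same, moving the name of the rule from memory to the history track of the new inner cell. Each walk starts and stops at a marked cell. The loop has just been entered when the cell inside the left marker has no history, and it is left when that cell records a halting rule. So a forward run is realized by a machine, and so is its inverse.

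Make a forward run for $\chi$, add the tape track to the copy track cell by cell, and invert the forward run. Exchange these two tracks. Make a forward run for $\chi^{-1}$, subtract the tape track from the copy track, and invert that run. Only $(\mu',\alpha')$ is left. Convert it into a state and a word on $x$, and remove the initial padding. Only the two conversions depend on $n$.

A single rule costs $O(l)$ edges. For each $t\geq1$, a bounded number of passes along the tape are made with $t$ padding cells on each side, and each such pass contributes $O(l\,16^{-lt}16^{-n_0})$ to \eqref{eq:depth}. The conversions obey the same bound with $t=1$, and the initial padding and its removal contribute $O(16^{-n_0})$. The sum is bounded as claimed, independently of $l$.
\end{proof}

\head{Proof of Proposition \ref{prop:machine}.}
Given a program $\iota$ with an extra input $\pm$, regard it as a pair of programs, and assemble a machine $\cM(\iota)$ as follows. Take the two drivers. Connect the exits of the $x$-driver to the entries of the $y$-driver by the controller of Lemma \ref{lem:controller}. Connect the exits of the $y$-driver to the entries of the $x$-driver by a second copy, with the blocks exchanged. Thus, while one block is being driven, the code lies on the other. Add an unbranched path from a new vertex $o$ to the entry ``start'' of the second controller. This path begins with an identity edge, leads from $\id$ to $(\Phi_{t_0}(x/4),\Psi_{t_0}(y/4))$ on $\overline\DD{}^4$, and then pushes $[0^n]$ on $x$.

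The number of vertices is $O(n)$. Take the least $n$ for which the codes of $\cM(\iota)$ can be numbered by words in $\{0,1\}^n$, and number them in order, using $0^n$ as the code for ``start''. Then $\chi_{\cM(\iota)}$ is a finite table computable from $\iota$. By Theorem \ref{thm:kleene}, there is an $\iota$ which computes $\chi_{\cM(\iota)}$ and its inverse. Put $\cM=\cM(\iota)$. This machine carries out the protocol for $\cM$ itself.

Let $*$ be the entry of the $x$-driver for the order ``class'' with $a=b=c=0$, and let
$$\psi_q(x,y)=\big(\Phi_0(x),\ \pi_{[\alpha_q]}\Psi_0(y)\big),$$
where $\alpha_q$ is the code of call 1 at $q^0$. For $e:q\to q'$, let $w_e$ consist of the rounds $0\leq t<(4m+1)m$, started at $\psi_q$ on $\overline\Omega_e$. By \eqref{eq:drift}, the current vertex travels from $q^0$ to $q'^0$, and stays on $e$ and the two stretched vertices. Each forward crossing of $e$ applies $\gamma_e$ to the simulated point, and each backward crossing undoes it. This proves (1). For (2), let $w_o$ be the path from $o$, continued up to the end of round $-1$. By the choice of $t_0$, the current vertex stays on the stretched vertex $o$.

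The edges used in a round reveal $i$, $j$, the messages and the codes. The factors $w_e$ begin at exactly those rounds for which $i=j=0$ and the current vertex has the form $q^0$. The edge $e$ is determined by its endpoints and the results of the tests. This proves (3). \qed

\section{Stability of the machine under perturbation}\label{sec:renorm}

In this section we choose the parameters so that $\cM$ withstands all small perturbations. We include an extra variable $h\in\DD^\ell$, which the unperturbed machine sends to $0$; here $\ell\geq1$ is arbitrary.

Let $\cV$ be the Banach space of families $v=(v_e',v_e'')$, indexed by the edges, of bounded holomorphic maps $\Omega_e\times\DD^\ell\to\CC^4\times\CC^\ell$. Put
$$G^v_e(u,h)=\big(\gamma_e(u)+D\gamma_e(u)\,v'_e(u,h),\ v''_e(u,h)\big).$$
Edges leaving the same vertex have disjoint domains. So these maps define a partial self-map $G^v$ of $\{\mbox{vertices}\}\times\CC^{4+\ell}$. Let $B=\{o\}\times\DD^{4+\ell}$.

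\begin{thm}\label{thm:robust}
The machine $\cM$ can be chosen so that there is an infinite path $I$ with the following properties, for all small $v\in\cV$.
\begin{enumerate}
\item The $G^v$-orbit of every point of $B$ is defined for all time and follows $I$.
\item For every $\delta>0$ there is an $N$ such that, if $n,n'\geq N$ and $I_{n+t}=I_{n'+t}$ for $|t|\leq N$, then $(G^v)^n(B)\cup(G^v)^{n'}(B)$ has diameter less than $\delta$.
\item No bi-infinite limit of shifts of $I$ is periodic.
\end{enumerate}
\end{thm}

\head{Cancellation to first order.}
Let $E_e(v)$ be the error of the path $w_e$ at the frame $\psi_q$, formed with the field $v'_{e'}(\cdot,0)$ on each edge $e'$. Let $\cV_0\subset\cV$ consist of the families for which $v_e$ depends only on the label of $e$. Choosing one edge with each label gives a projection $\Pi:\cV\to\cV_0$ of norm $1$. We identify a family of fields on the domains $\Omega_e$ with an element of $\cV$ which is independent of $h$ and has $v''=0$.

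\begin{lem}\label{lem:first}
If $s$ and then $\eps$ are chosen small, there is a constant $K\geq1$, independent of $n_0$, such that
$$E_e(v)=\gamma_e^*\eta_{q'}(v)-\eta_q(v)+(Lv)_e+(L'v)_e$$
for all edges $e:q\to q'$. Here each $\eta_q$ is a bounded operator from $\cV$ to the bounded holomorphic fields on $\Delta^+\times\Delta^+$, and $L,L'$ are operators on $\cV$ with
$$L(\cV)\subset\cV_0,\qquad\|L\|\leq K,\qquad\|L|_{\cV_0}\|\leq1/4,\qquad\|L'\|\leq K4^{-n_0}.$$
\end{lem}

\begin{proof}
All frames along $w_e$ are products of a frame in $x$ and a frame in $y$. So the two components of the error can be treated separately, and in the same way. We treat the $x$-component. Call a step \emph{active} if it lies in the $x$-driver, and \emph{passive} otherwise. Constants $C$ are independent of $s$, $\eps$ and $n_0$, and constants $K$ are independent of $n_0$. We omit the factor $\|v\|$ from the estimates.

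\emph{Step 1: the change of coordinates.} Take the $x$-components of $\Pi v$ on the edges acting on $x$, and restrict them to $y=0$, $h=0$. This gives an element of $V$, with the zero field for any gate that does not occur. Let $\xi$ be the field attached to it by Proposition \ref{prop:correct}. From the error of each call to the $x$-driver, leading from $\Phi$ to $\Phi'$ say, subtract $\Phi'^*\xi-\Phi^*\xi$. The subtracted terms telescope, and we absorb them by including $\Phi_0^*\xi$ in every $\eta_q$.

\emph{Step 2: regrouping.} Count each run of a controller with the call before it. Split each round into two parts. Attach calls 1--8 to the edge of $\widetilde\cM$ that is crossed, and calls 9--10 to the vertex that is reached. As $t$ runs over $\ZZ$, equation \eqref{eq:drift} shows that each edge and each vertex receives exactly one part for each pair $(i,j)$.

Let $S_e$ be the sum of the errors of all parts attached to the $4m+1$ edges from $q^0$ to $q'^0$ and to their terminal vertices. It differs from the sum over $0\leq t<(4m+1)m$ by finitely many parts within distance $m+1$ of $q^0$, and by the corresponding parts near $q'^0$ with opposite signs. These involve only the orders ``wait'', ``class'' and ``turn''. Hence they are defined on $\Delta^+\times\Delta^+$ and depend only on $q$, respectively $q'$; the latter are pulled back by $\gamma_e$. We absorb them in $\eta_q$ and $\eta_{q'}$. It remains to estimate $S_e$, which involves at most $C$ calls.

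\emph{Step 3: passive steps.} Fix an edge of $\widetilde\cM$, an index $j$, and a class, and let $i$ run over that class. The messages and codes do not depend on $i$. So the passive steps use the same edges of $\cM$, with the same frames in $y$ and the same stacks on $x$. The same is true at a vertex of $\widetilde\cM$ when $i$ runs over both classes. Therefore the passive terms of $S_e$ fall into groups
\begin{equation}\label{eq:group}
\sum_i(\pi_\alpha\circ\Phi_i)^*X,
\end{equation}
possibly pulled back by $\gamma_e$. The sum is over a balanced family, and $X$ is the $x$-component of $v'_{e'}(\cdot,Y,0)$, where the edge $e'$ and the current value $Y$ of the other block do not depend on $i$.

The affine Taylor polynomial of $X$ at $\pi_\alpha(0)$ contributes zero to \eqref{eq:group}. The remainder is at most $C(s16^{-|\alpha|})^2$ on the images of the frames, and pulling back multiplies it by at most $C16^{|\alpha|}/s$. So \eqref{eq:group} is bounded by $Cs16^{-|\alpha|}$.

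The groups with $|\alpha|\geq n_0/2$ contribute at most $K4^{-n_0}$ in total. This follows from \eqref{eq:depth} for the middle parts, from a geometric series for the sweeps, and from the fixed size of the $y$-driver for the rest. We put these groups in $L'$, along with any other terms from middle parts, which obey the same bound. The remaining groups occur in sweeps, where $\alpha$ consists of zeros and the other stack has at least $n_0/2-1$ zeros on top. Thus $\|Y\|\leq C4^{-n_0}$. Replace $Y$ by $0$, and put the difference in $L'$. What is left is bounded by $Cs$. It depends on the messages but not on the codes, and so it depends only on the label of $e$. We put it in $L$.

\emph{Step 4: active steps.} Here the other stack has $n_0$ zeros on top. Replace $Y$ by $0$ again, and put the difference, which is at most $K16^{-n_0}$, in $L'$. What is left is bounded by $K$ and depends only on the label of $e$. We put it in $L$. If $v\in\cV_0$, it is bounded by $C\eps$, by \eqref{eq:correct} and Step 1.

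Altogether $\|L|_{\cV_0}\|\leq C(s+\eps)$, which proves the lemma.
\end{proof}

\head{The renormalization operator.}
Let $e_*$ be the edge entering $*$; it is the last edge of every $w_e$. For a small constant $\sigma>0$, define
$$\Theta^v_q(u,h)=\Big(\psi_q\big(u+\eta_q(v)(u)\big),\ \ \sigma h+v''_{e_*}\big(\gamma_{e_*}^{-1}\psi_q(u),0\big)\Big).$$
For small $v$, this map is defined and injective for $u$ in a slightly smaller copy of $\Delta^+\times\Delta^+$, which still contains every $\overline\Omega_e$ and $\gamma_e(\overline\Omega_e)$. Write $G^v_w$ for the composition along a path $w$. We define $\cR(v)\in\cV$ by
\begin{equation}\label{eq:renorm}
G^v_{w_e}\circ\Theta^v_q=\Theta^v_{q'}\circ G_e^{\cR(v)}\qquad\mbox{on }\Omega_e\times\DD^\ell.
\end{equation}
This makes sense for small $v$, because for $v=0$ all intermediate points lie in compact subsets of the domains of their edges. We have $\cR(0)=0$.

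\begin{lem}\label{lem:contract}
If $n_0$ is large and $\sigma$ is small, then $\|\cR(v)\|_*\leq\|v\|_*/2$ for all small $v$, where $\|\cdot\|_*$ is an equivalent norm on $\cV$.
\end{lem}

\begin{proof}
Expand \eqref{eq:renorm} to first order; by Cauchy's estimates the remainders are $O(\|v\|^2)$. On the first edge of $w_e$, the extra variable equals $\sigma h+O(\|v\|)$, and on all later edges it is $O(\|v\|)$. So, to first order, the first component of $\cR(v)_e$ is
$$\eta_q(v)+E_e(v)-\gamma_e^*\eta_{q'}(v)+O(\sigma\|v\|).$$
The second component vanishes to first order, by the choice of $\Theta^v_{q'}$. Hence
$$\cR(v)=Lv+L'v+O(\sigma\|v\|)+O_\sigma(\|v\|^2).$$
For the norm $\|v\|_*=\|\Pi v\|+4K\|v-\Pi v\|$, Lemma \ref{lem:first} gives $\|L\|_*\leq1/4$. Choose $n_0$ so that $\|L'\|_*\leq1/8$. This fixes the machine. Then choose $\sigma$ small, and finally take $v$ small.
\end{proof}

\head{Proof of Theorem \ref{thm:robust}.}
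By Lemma \ref{lem:contract}, all the perturbations $\cR^j(v)$ are small. By Proposition \ref{prop:machine}(2), $G^v_{w_o}$ maps $B$ into $\Theta^v_o(B)$. For a path $p=e_1e_2\cdots$, write $w(p)=w_{e_1}w_{e_2}\cdots$. By \eqref{eq:renorm}, if $B$ follows $p$ under $G^{\cR(v)}$, then it follows $w_ow(p)$ under $G^v$. Induction gives (1), where $I$ is the infinite path with $I=w_ow(I)$.

A large time $n$ falls within a factor $w_e$ of $I$, where $e=I_{n_1}$ for some large $n_1$. By \eqref{eq:renorm}, the set $(G^v)^n(B)$ lies in the image of $(G^{\cR(v)})^{n_1}(B)$ under $G^v_p\circ\Theta^v_q$, where $p$ is the part of $w_e$ before time $n$. This map sends the polydisk $\Omega_e\times\DD^\ell$ into a fixed compact subset of $\Omega_{I_n}\times\DD^\ell$, so it is a uniform contraction for the Kobayashi metrics. By Proposition \ref{prop:machine}(3), a long window of $I$ around $n$ determines $p$ and a long window around $n_1$. Given $j$, it follows that for large $N$ both sets in (2) lie in the image of one composition of $j$ such contractions. This proves (2).

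By Proposition \ref{prop:machine}(3) again, a bi-infinite limit of shifts of $I$ is, in a unique way, a shift of $w(I')$, where $I'$ is another such limit. If it were periodic, $I'$ would be periodic with a smaller period. This proves (3). \qed

\section{Stable endomorphisms that are not Axiom A}\label{sec:endo}

In this section we prove Theorem \ref{thm:main}. We make $G^v$ an inverse branch of an endomorphism, and we arrange that every other inverse branch lands either in $B$ or in a distant region free of critical values. Take $\ell=k-4$.

\head{The skew product.}
Number the vertices of $\cM$ by distinct integers. For an edge $e:q\to q'$, let $N_e$ be the closure of $D(q,1/4)\times\Omega_e$ in $\CC^5$. These sets are disjoint. Let $G$ be the map equal to $(q',\gamma_e(u))$ on $N_e$. For $Y\in\CC^5$, write $Y^+=(Y_2,\dots,Y_5,Y_1)$, and take powers coordinatewise.

By Runge's theorem, applied in one variable at a time, there is a polynomial map $H$ of $\CC^5$ such that $Y^+\mapsto H(Y)$ is as close to $G$ on $\bigcup N_e$ as we wish. Let $d\geq3$ exceed its degree. After adding a small term, we may assume that $H$ has leading part $bY^d$ with $b\neq0$. Put
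$$W_\kappa(Y)=Y^++\kappa H(Y)^d,\qquad t=|\kappa|^{-1/(d^2-1)},$$
and let $\mathcal C$ be the cone $\{X\in\CC^5:\|X\|\leq2\min_j|X_j|\}$.

\begin{lem}\label{lem:far}
As $\kappa\to0$, the equation $W_\kappa(Y)=X$ has $d^{10}$ simple solutions in both of the following cases, with uniform estimates.
\begin{enumerate}
\item If $X$ lies in a fixed bounded set, one solution satisfies $Y^+=X+o(1)$. The others satisfy $\|Y\|\asymp t$, $\|H(Y)\|\asymp t^d$ and $H(Y)\in\operatorname{int}\mathcal C$.
\item If $X\in\mathcal C$ and $\|X\|\geq t^2$, all solutions satisfy $H(Y)\in\operatorname{int}\mathcal C$ and $\|H(Y)\|\asymp\|Y\|^d\asymp t^d(\|X\|/t)^{1/d}$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), put $Y=\kappa^{-1/(d^2-1)}\xi$. The equation tends to $\xi^++b^d\xi^{d^2}=0$. Eliminating $\xi_2,\dots,\xi_5$ leaves $\xi_1=c\,\xi_1^{d^{10}}$ with $c\neq0$. So the limit equation has $d^{10}$ simple solutions. One is $0$, and each of the others has nonzero coordinates of equal modulus. These solutions persist, and by B\'ezout's theorem there are no more. The one near $\xi=0$ is the solution near $Y^+=X$ given by the implicit function theorem.

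In case (2), put $Y=t_1\xi$, where $\kappa t_1^{d^2}=\|X\|$. Then $|t_1|=t(\|X\|/t)^{1/d^2}$ tends to infinity, and $t_1/\|X\|\to0$. The equation is a small perturbation of $b^d\xi^{d^2}=X/\|X\|$. The latter has $d^{10}$ simple solutions, and the moduli of the coordinates of $\xi^d$ have ratios at most $2^{1/d}$.
\end{proof}

Fix a small $\kappa$, and a point $Y_0$ with $H(Y_0)=(o,0)$. For a large constant $\Lambda$, put
\begin{gather*}
\Sigma=\{X\in\mathcal C:t^2\leq\|X\|\leq\Lambda^{1/2}\},\\
\mathcal D=\{(z,Y):|z|<2,\ \|Y\|<\Lambda^{1/2}\}.
\end{gather*}
The set $\Sigma$ is disjoint from the $N_e$. For a constant $R$, much larger still, define a map of $\CC\times\CC^5\times\CC^5$ by
$$F(z,X,Y)=\Big(R(z^d-z),\ \ Y^++\Lambda z\,(Y-Y_0)^++\kappa X^d,\ \ R\big(X-H(Y)\big)\Big).$$
If $k>11$, add $k-11$ further coordinates on which $F$ acts by $R(z^d-z)$, and include them in $\mathcal D$ with radius $2$. The leading part of $F$ vanishes only at the origin, so $F\in\cH_d(\PP^k)$. It is a skew product, and its base is hyperbolic for large $R$, since the critical points of the base escape.

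On $N_e\times\mathcal D$, we write $X=(X_1,u)$ and use the coordinates $u$ and
$$h=\big(4(X_1-q),\ z/2,\ \Lambda^{-1/2}Y\big).$$
This identifies the interior of $N_e\times\mathcal D$ with $\Omega_e\times\DD^\ell$, and $B$ with $D(o,1/4)\times\DD^4\times\mathcal D$. Put $O=B\cup(\operatorname{int}\Sigma\times\mathcal D)$.

\begin{prop}\label{prop:branches}
For suitable choices of $H,\kappa,\Lambda,R$, there are a ball $U$ about $F$ in $\cH_d(\PP^k)$ and a compact set $K_0\subset O$ such that, for all $f\in U$:
\begin{enumerate}
\item the set $(\Sigma\cup\bigcup N_e)\times\overline{\mathcal D}$ contains no critical value of $f$;
\item over $\bigcup N_e\times\overline{\mathcal D}$, there is an inverse branch $g_f$, depending continuously on $f$, which equals $G^v$ for some $v$ to which Theorem \ref{thm:robust} applies;
\item all other preimages of a point of the set in {\rm(1)} lie in $K_0$, and at least one of them lies in $B$.
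\end{enumerate}
\end{prop}

\begin{proof}
Let $F_1$ be the map $F$ with $R=1$. The $F$-preimages of $(z',X',Y')$ are the $F_1$-preimages of $(z'/R,X',Y'/R)$. We first solve $F_1(z,X,Y)=(0,X',0)$ for $X'\in\Sigma\cup\bigcup N_e$. Then $X=H(Y)$, and $z$ is $0$ or a root of unity.

If $z=0$, the remaining equation is $W_\kappa(Y)=X'$. For $X'\in N_e$, Lemma \ref{lem:far} gives one solution with $Y^+$ close to $X'$, and thus with $X$ close to $G(X')$. All other solutions, and all solutions for $X'\in\Sigma$, lie in $\operatorname{int}\Sigma\times\mathcal D$ when $\kappa$ is small and then $\Lambda$ is large.

If $|z|=1$, division by $1+\Lambda z$ turns the equation into
$$W_{\kappa/(1+\Lambda z)}(Y)=Y_0^++O(\Lambda^{-1/2}).$$
Apply Lemma \ref{lem:far}(1) as $\Lambda\to\infty$. One solution has $Y$ close to $Y_0$, so it lies in $B$. The others have $\|X\|\asymp\Lambda^{d/(d^2-1)}$. Since $d/(d^2-1)<1/2$, they lie in $\operatorname{int}\Sigma\times\mathcal D$.

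We have found $d^k$ simple preimages. By compactness, the same description holds for $F$ when $R$ is large, and then for all $f$ near $F$. The distinguished branch has $u$-component close to $\gamma_e$. Its $h$-component is small, because $X_1$ is close to $q'$, $z$ is close to $0$, and $Y$ is bounded independently of $\Lambda$. This gives (2).
\end{proof}

\head{The structure of the Julia set.}
Fix $f\in U$, write $g=g_f$, and let
$$A_f=\bigcap_{N\geq0}\ \overline{\bigcup_{n\geq N}g^n(B)}$$
be the accumulation set of $B$ under $g$. It is compact and nonempty, and $g(A_f)=A_f$. So $f$ restricts to a homeomorphism of $A_f$, with inverse $g$. The {\bf itinerary} of $a\in A_f$ is the sequence of edges $e$ with $g^n(a)\in N_e\times\overline{\mathcal D}$, for $n\in\ZZ$. It is a limit of shifts of $I$. By Theorem \ref{thm:robust}, it determines $a$ and is not periodic. It never uses the edge leaving $o$.

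\begin{lem}\label{lem:julia}
We have
$$A_f\subset J_f\subset K_0\cup\bigcup_{n\geq1}g^n(K_0\cap B)\cup A_f.$$
If the forward orbit of $a\in J_f$ never enters $A_f$, then $\|(Df^n(a))^{-1}\|\to0$ along a subsequence.
\end{lem}

\begin{proof}
The set on the right is compact. By Proposition \ref{prop:branches}, it is backward invariant and contains no critical value. So its points lie in no $f^n(C_f)$, and it contains $J_f$. By part (3) of that proposition, $J_f$ meets $B$. The diameter of $g^n(B)$ tends to $0$, by Theorem \ref{thm:robust}(2) with $n=n'$. Hence $A_f\subset J_f$.

An orbit in $J_f$ which avoids $A_f$ visits $K_0$ infinitely often. The inverse branch from one visit to the previous visit is $g^n$, for some $n\geq0$, followed by a branch other than $g$. It continues analytically along every path in $O$, with values in $K_0$. So it lifts holomorphic disks in $O$ to disks in $K_0$, and it contracts the Kobayashi metric of $O$ by a fixed factor. That metric is comparable to the Euclidean metric on $K_0$.
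\end{proof}

\head{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}.}
By Lemma \ref{lem:julia}, $J_f$ contains no critical value, and hence no critical point. A cycle in $J_f$ avoids $A_f$, so it is repelling by the same lemma. This proves (2).

The iterates $g^n$, $n\geq0$, are not equicontinuous on $A_f$. Otherwise nearby points of $A_f$ would have the same itinerary for $n\geq0$, and there would be only finitely many such one-sided itineraries. The shift maps this finite set onto itself, so all itineraries would be periodic, which is false. If $f$ were hyperbolic, its inverse branches would contract small balls centered on $J_f$ uniformly, giving equicontinuity. If $A_f$ were disjoint from $PC_f$, Theorem \ref{thm:ueda} would give equicontinuity as well. This proves (3) and (4).

A point of $K_0$ lies in no $f^n(C_f)$ with $f\in U$. By Theorem \ref{thm:bbd}, $U$ lies in the stability locus, which proves the corollary, and we obtain the compact family $\cJ$. To prove (1), it is enough to show that two maps $\zeta,\zeta'\in\cJ$ with $\zeta(f_0)=\zeta'(f_0)=a$ coincide. For then each evaluation map $\cJ\to J_f$ is a homeomorphism, and $h_f(\zeta(F))=\zeta(f)$ is the required motion.

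If the orbit of $a$ avoids $A_{f_0}$, we conclude by Lemmas \ref{lem:julia} and \ref{lem:unique}. Suppose that $a\in A_{f_0}$. For every $f$, the set $J_f$ lies in the union of the disjoint compact sets $\Sigma\times\overline{\mathcal D}$ and $N_e\times\overline{\mathcal D}$. Since $U$ is connected, the one containing $f^n(\zeta(f))$ does not depend on $f$. So the orbit of $\zeta(f)$ never visits $K_0$, and $\zeta(f)\in A_f$ by Lemma \ref{lem:julia}. The same argument applied to $g_f^n(\zeta(f))$ shows that the whole itinerary of $\zeta(f)$ is that of $a$. This holds for $\zeta'$ too, and so $\zeta=\zeta'$.

Finally, suppose that $f_0^n(a)\in A_{f_0}$. By the previous case, $f^n(\zeta(f))=f^n(\zeta'(f))$ for all $f$. Since $a$ is not a critical point of $f_0^n$, the maps $\zeta$ and $\zeta'$ agree near $f_0$, and hence on $U$. \qed

\section{Remaining Questions}

\begin{question}
Is every stable component of the space of polynomial skew products of $\CC^2$ hyperbolic? Our construction uses two stacks, each able to hold the simulated vertex while the other block is corrected. A one-dimensional fiber seems to leave room for only one.
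\end{question}

\begin{question}
What is the least $k$ for which Theorem \ref{thm:main} holds, and can one take $d=2$? Our proof gives no useful bound on the degree.
\end{question}

\begin{question}
Theorem \ref{thm:main} gives a conjugacy on the Julia set only. Is an endomorphism of $\PP^k$ which is structurally stable on all of $\PP^k$ necessarily Axiom A?
\end{question}

\begin{thebibliography}{ABDPR}

\bibitem[AB]{AB} M.~Astorg and F.~Bianchi, Hyperbolicity and bifurcations in holomorphic families of polynomial skew products, \emph{Amer. J. Math.} 145 (2023).

\bibitem[ABDPR]{ABDPR} M.~Astorg, X.~Buff, R.~Dujardin, H.~Peters and J.~Raissy, A two-dimensional polynomial mapping with a wandering Fatou component, \emph{Ann. of Math.} 184 (2016).

\bibitem[Ben]{Ben} C.~H. Bennett, Logical reversibility of computation, \emph{IBM J. Res. Develop.} 17 (1973).

\bibitem[Ber]{Ber} P.~Berger, Lectures on structural stability in dynamics, arXiv:1703.00092.

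\bibitem[BB]{BB} P.~Berger and S.~Biebler, Emergence of wandering stable components, \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem[BBD]{BBD} F.~Berteloot, F.~Bianchi and C.~Dupont, Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\PP^k$, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem[BJX]{BJX} F.~Bianchi, Z.~Ji and J.~Xie, Equilibrium webs and stability for arbitrary families of endomorphisms of projective spaces, arXiv:2611.06211.

\bibitem[DH]{DH} L.~DeMarco and S.~L. Hruska, Axiom A polynomial skew products of $\CC^2$ and their postcritical sets, \emph{Ergodic Theory Dynam. Systems} 28 (2008); arXiv:0704.0942.

\bibitem[DS]{DS} T.-C. Dinh and N.~Sibony, Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings, in \emph{Holomorphic dynamical systems}, Lecture Notes in Math. 1998, Springer, 2010.

\bibitem[Du]{Du} R.~Dujardin, Non-density of stability for holomorphic mappings on $\PP^k$, \emph{J. \'Ec. polytech. Math.} 4 (2017).

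\bibitem[DRS]{DRS} B.~Durand, A.~Romashchenko and A.~Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012).

\bibitem[FW]{FW} J.~E. Forn{\ae}ss and B.~Weickert, Attractors in $\PP^2$, in \emph{Several complex variables}, MSRI Publ. 37, 1999.

\bibitem[Ga]{Ga} P.~G\'acs, Reliable computation with cellular automata, \emph{J. Comput. System Sci.} 32 (1986).

\bibitem[J1]{J1} M.~Jonsson, Dynamics of polynomial skew products on $\CC^2$, \emph{Math. Ann.} 314 (1999).

\bibitem[J2]{J2} M.~Jonsson, Holomorphic motions of hyperbolic sets, \emph{Michigan Math. J.} 45 (1998).

\bibitem[KV]{KV} K.~Khodjasteh and L.~Viola, Dynamically error-corrected gates for universal quantum computation, \emph{Phys. Rev. Lett.} 102 (2009).

\bibitem[Ly]{Ly} M.~Lyubich, Some typical properties of the dynamics of rational mappings, \emph{Russian Math. Surveys} 38 (1983).

\bibitem[MSS]{MSS} R.~Ma\~n\'e, P.~Sad and D.~Sullivan, On the dynamics of rational maps, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 16 (1983).

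\bibitem[Mo]{Mo} C.~Moore, Generalized shifts: unpredictability and undecidability in dynamical systems, \emph{Nonlinearity} 4 (1991).

\bibitem[Ro]{Ro} H.~Rogers, \emph{Theory of recursive functions and effective computability}, McGraw-Hill, 1967.

\bibitem[Ta]{Ta} J.~Taflin, Blenders near polynomial product maps of $\CC^2$, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem[Ue]{Ue} T.~Ueda, Critical orbits of holomorphic maps on projective spaces, \emph{J. Geom. Anal.} 8 (1998).

\bibitem[VK]{VK} L.~Viola and E.~Knill, Robust dynamical decoupling of quantum systems with bounded controls, \emph{Phys. Rev. Lett.} 90 (2003).

\end{thebibliography}

\end{document}
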